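\documentclass[letterpaper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\ov}{\overline}
\newcommand{\col}{\colon}
\newcommand{\dd}{\partial}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Po}{\operatorname{P}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bsh}{{\boldsymbol h}}

\theoremstyle{plain}
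\newtheorem{theorem}{Theorem}[section]
\newtheorem*{Main Theorem}{Main Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{bfchunk}{\begin{chunk}\textit}{\end{chunk}}

\numberwithin{equation}{theorem}

\begin{document}
\title[Local rings with three relations]{Poincar\'e series of modules\\ over local rings with three relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider local rings $R$ of residue characteristic zero whose completion is the quotient of a regular local ring by an ideal with three generators. By a theorem of Bruns, the finite free resolutions of such ideals are essentially arbitrary. We prove that the infinite free resolutions over $R$ are nevertheless well behaved: the Poincar\'e series of all finitely generated $R$-modules are rational and have a common denominator. More precisely, $R$ is a complete intersection, or a Golod ring, or a Golod quotient of a hypersurface, or a generalized Golod ring of level two, and the case can be read off the Koszul relations. By an example of Roos, the number three cannot be increased.
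\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\fm,k)$ be a commutative Noetherian local ring. The ranks of the modules in a minimal free resolution of a finitely generated $R$-module $M$ are recorded by its {\it Poincar\'e series}
$$
\Po^R_M(z)=\sum_{i\ge 0}\rank_k\Tor_i^R(M,k)\,z^i\,.
$$
Serre and Kaplansky asked whether $\Po^R_k(z)$ is always a rational function, and Anick \cite{Anick} showed that it is not. What remains of their problem is to locate the border of rationality. In the terminology of Roos \cite{Roos}, the ring $R$ is {\it good} if there is a single nonzero polynomial $d(z)$ such that $d(z)\Po^R_M(z)$ is a polynomial for every $M$; otherwise $R$ is {\it bad}.

Write the completion as $\widehat R=Q/I$, where $(Q,\fn,k)$ is a regular local ring and $I\subseteq \fn^2$. This is a {\it minimal Cohen presentation}, and $e=\dim Q$ is the embedding dimension of $R$. There are two basic measures of the size of the presentation. One is the projective dimension of $\widehat R$ over $Q$, called the {\it codepth} of $R$. The other is the minimal number of generators of $I$, called the {\it number of relations} of $R$.

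For the first measure the border is known. Rings of codepth at most three are good, by work of Weyman \cite{Wey} and of Avramov, Kustin and Miller \cite{AKM}, and Roos \cite{Roos} found bad rings of codepth four.

For the second measure there is a gap. A ring with at most two relations is a complete intersection or a Golod ring, see Shamash \cite{Sha}, and so it is good. One of the bad rings of Roos, namely
$$
(*)\qquad k[[x,y,u,v]]/(x^2,\,xy,\,u^2,\,uv)\,,
$$
has four relations. This leaves the question: Is every local ring with three relations good?

The results on small codepth rest on structure theorems for the finite free resolution of $I$, and no such theorem can be expected here. Burch \cite{Burch} and Kohn \cite{Kohn} showed that ideals with three generators can have any projective dimension. Bruns \cite{Bruns} showed that every finite free resolution agrees, apart from its first few terms, with the resolution of such an ideal. The other results on rings with few relations of which we are aware also bound the codepth, or the degrees of the relations. They concern almost complete intersections of codimension four \cite{KP}, Koszul algebras defined by four quadrics \cite{MM}, and rings defined by $n+1$ general quadrics in $n$ variables \cite{DG}.

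We answer the question in residue characteristic zero. In the statement, $K^R$ is the Koszul complex on a minimal generating set of $\fm$. Golod homomorphisms and generalized Golod rings are recalled in \ref{Massey}.

\begin{Main Theorem}
Let $(R,\fm,k)$ be a local ring of embedding dimension $e$ with at most three relations, and assume that $k$ has characteristic zero.

There is a polynomial $d_R(z)\in\mathbb Z[z]$ such that each finitely generated $R$-module $M$ satisfies
$$
\Po^R_M(z)=\frac{p_M(z)}{d_R(z)}\qquad\text{for some}\quad p_M(z)\in\mathbb Z[z]\,,
$$
and $p_k(z)=(1+z)^e$.

If $R$ is not a complete intersection and $\rho=\rank_k\big(\HH_1(K^R)\cdot\HH_1(K^R)\big)$, then the following hold.
\begin{enumerate}[\quad\rm(1)]
\item If $\rho=0$, then $R$ is a Golod ring.
\item If $\rho=1$ or $\rho=2$, then there is a surjective Golod homomorphism from a hypersurface ring onto $\widehat R$.
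\item If $\rho=3$, then $R$ is a generalized Golod ring of level $2$.
\end{enumerate}
\end{Main Theorem}

The number $\rho$ counts how many of the three Koszul relations can be included in a minimal system of syzygies of $I$. There is no assumption on the codepth, on the associated primes of $I$, or on a grading. In view of $(*)$, the border is now located for the second measure as well:

\begin{Corollary}
All local rings of residue characteristic zero with at most $r$ relations are good if and only if $r\le 3$.
\end{Corollary}

The proof adapts the method used by Rossi and \c Sega \cite[Lemma 1.2]{RS} for compressed Gorenstein rings, which they trace back to \cite{Low} and \cite{AIS}. They construct a trivial Massey operation by showing that all homology classes have representatives in a suitable power of $\fm$, and that products of representatives are boundaries of elements of the same power. Ahangari Maleki \cite{Mal} applied this method to powers of other ideals.

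In our situation no ideal of $R$ is at hand for this purpose. We work instead in a DG algebra that is free over $Q$, and we replace the powers of $\fm$ by acyclic DG ideals. These come from the module of syzygies of $I$, which is reflexive of rank two, by means of the Griffiths vanishing theorem on a resolution of singularities. The idea of obtaining acyclic subcomplexes of the Koszul complex from a vanishing theorem is that of Skoda complexes \cite{EL}; Lazarsfeld and Lee \cite{LL} used it to study syzygies of multiplier ideals. This is the only step that needs characteristic zero. We do not settle the question in positive or mixed characteristic.

Section 1 contains the criterion for a trivial Massey operation, Lemma \ref{criterion}. The acyclic complexes are produced in Section 2 and are assembled into DG ideals in Section 3. In Section 4 we verify the hypotheses of the criterion. The Main Theorem is deduced in Section 5.

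\section{Trivial Massey operations}

All DG algebras are graded-commutative and nonnegatively graded. We use the notation $A\langle X\rangle$ of \cite[\S 6]{Avr98} for the adjunction of exterior variables in odd degrees and divided power variables in even degrees. A complex is called {\it acyclic} if all of its homology is zero, including in degree zero.

\begin{bfchunk}{Tate complexes.}
\label{Tate}
Let $R=Q/I$ be a minimal Cohen presentation of a complete local ring. Let $x_1,\dots,x_e$ and $f_1,\dots,f_r$ be minimal generating sets of $\fn$ and $I$, respectively. We write
$$
L=Q\langle T_1,\dots,T_e\mid \dd T_i=x_i\rangle
$$
for the Koszul complex, which resolves $k$ over $Q$. Since $I\subseteq\fn^2$, we can choose $g_j\in \fn L_1$ with $\dd g_j=f_j$. For a subset $J$ of $\{1,\dots,r\}$ we set
$$
F^J=(R\otimes_QL)\langle Y_j,\ j\in J\mid \dd Y_j=g_j\rangle\,,
$$
where each $Y_j$ has degree $2$.

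If the elements $f_j$ with $j\in J$ form a regular sequence and $P$ is the quotient of $Q$ by them, then $F^J$ is obtained by applying $R\otimes_P-$ to Tate's minimal resolution of $k$ over $P$, see \cite{Tate}. If $J=\{1,\dots,r\}$, then $F^J$ is the subalgebra of an acyclic closure of $k$ over $R$ generated by the variables of degrees $1$ and $2$, see \cite[\S 6.3]{Avr98}.
\end{bfchunk}

\begin{bfchunk}{Massey operations and rationality.}
\label{Massey}
Let $A$ be a DG algebra with $\HH_0(A)=k$. For a homogeneous element $a$ we set $\ov a=(-1)^{|a|+1}a$. Let $\bsh$ be a homogeneous $k$-basis of $\HH_{\ge1}(A)$. A {\it trivial Massey operation} on $A$ is a function $\mu\col\bigsqcup_{n\ge1}\bsh^n\to A$ with homogeneous values, such that $\mu(h)$ is a cycle representing $h$ for each $h\in\bsh$, and
\begin{equation}
\label{tmo}
\dd\mu(h_1,\dots,h_n)=\sum_{i=1}^{n-1}\ov{\mu(h_1,\dots,h_i)}\,\mu(h_{i+1},\dots,h_n)\qquad\text{for $n\ge2$.}
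\end{equation}

Assume that $F^J$ has a trivial Massey operation with values in $\fm F^J$. We use the following terminology.
\begin{enumerate}[\quad\rm(a)]
\item If the $f_j$ with $j\in J$ form a regular sequence, then $P\to R$ is a {\it Golod homomorphism}. When $J=\emptyset$, the ring $R$ is a {\it Golod ring}.
\item If $J=\{1,\dots,r\}$, then $R$ is a {\it generalized Golod ring of level $2$}, in the sense of Avramov \cite{Avr94}.
\end{enumerate}
In both cases Gulliksen's construction of a minimal resolution of $k$, see \cite{Gu2}, gives $\Po^R_k(z)=(1+z)^e/d_R(z)$, where
\begin{equation}
\label{denominator}
d_R(z)=(1-z^2)^{|J|}\Big(1-\sum_{i\ge1}\rank_k\HH_i(F^J)\,z^{i+1}\Big)\,.
\end{equation}
Furthermore, $d_R(z)$ and $d_R(z)\Po^R_M(z)$ are in $\mathbb Z[z]$ for each finitely generated $R$-module $M$. This is due to Levin in case (a), see \cite[Proposition 5.18]{AKM}, and to Avramov \cite[Theorem 1.5]{Avr94} in case (b).
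\end{bfchunk}

The next lemma is a variant of \cite[Lemma 1.2]{RS}. The operation is constructed on lifts to a larger DG algebra. The gain is that only products whose boundary lies in $\cZ\cV$ need to be controlled.

\begin{lemma}
\label{criterion}
Let $D$ be a DG algebra and let $\cZ$ and $\cV$ be DG ideals of $D$, with $\HH_0(D/\cZ)=k$. Assume the following:
\begin{enumerate}[\quad\rm(1)]
\item Each class in $\HH_{\ge1}(D/\cZ)$ is represented by the image of an element of $\cV$.
\item If $p\in\cV^2$ and $\dd p\in\cZ\cV$, then $p\in\dd\cV+\cZ$.
\end{enumerate}
Then $D/\cZ$ has a trivial Massey operation with values in the image of $\cV$.
\end{lemma}

\begin{proof}
We write $\mu_{i,j}$ for $\mu(h_i,\dots,h_j)$, and similarly for $\theta$. By induction on $n$, we construct homogeneous elements $\mu_{1,n}\in\cV$ and $\theta_{1,n}\in\cZ$ such that
$$
\dd\mu_{1,n}=p_{1,n}-\theta_{1,n}\,,\qquad\text{where}\quad p_{1,n}=\sum_{i=1}^{n-1}\ov{\mu_{1,i}}\,\mu_{i+1,n}\,.
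$$
For $n=1$ the sum is empty, and (1) provides $\mu_{1,1}$ whose image represents $h_1$.

Let $n\ge2$. Clearly $p_{1,n}\in\cV^2$. The sign rules give
$$
\dd(\ov a\,b)=-\ov{\dd a}\,b-a\,\dd b\qquad\text{and}\qquad \ov{\ov a\,b}=-a\,\ov b\,.
$$
When we compute $\dd p_{1,n}$, each triple product $\mu_{1,i}\,\ov{\mu_{i+1,j}}\,\mu_{j+1,n}$ thus occurs twice, with opposite signs. What remains is
$$
\dd p_{1,n}=\sum_{i=1}^{n-1}\big(\ov{\theta_{1,i}}\,\mu_{i+1,n}+\mu_{1,i}\,\theta_{i+1,n}\big)\in\cZ\cV\,.
$$
Now (2) provides $\mu_{1,n}$ and $\theta_{1,n}$. The images of the elements $\mu_{1,n}$ in $D/\cZ$ satisfy \eqref{tmo}.
\end{proof}

The requirement in \ref{Massey} that the values lie in $\fm F^J$ will be checked as follows.

\begin{lemma}
\label{minimal}
Set $F=F^J$. If a trivial Massey operation on $F$ takes values in the ideal $(\fm,T_1,\dots,T_e)F$, then it takes values in $\fm F$.
\end{lemma}

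\begin{proof}
By \eqref{tmo} and induction on $n$, it suffices to show that if $u\in(\fm,T_1,\dots,T_e)F$ and $\dd u\in\fm^2F$, then $u\in\fm F$.

Write $u=\sum_\alpha u_\alpha Y^{(\alpha)}$ with $u_\alpha\in R\otimes_QL$. Since $g_j\in\fn L_1$, if some $u_\alpha$ is not in $\fm(R\otimes_QL)$ and $\alpha$ is maximal with this property, then the coefficient of $Y^{(\alpha)}$ in $\dd u$ is congruent to $\dd u_\alpha$ modulo $\fm^2$. Hence $\dd u_\alpha\in\fm^2(R\otimes_QL)$. The component of $u_\alpha$ of degree zero is in $\fm$ by assumption. For $i\ge1$ the map
$$
k\otimes_QL_i\to(\fm/\fm^2)\otimes_QL_{i-1}
$$
induced by $\dd$ is injective, because $x_1,\dots,x_e$ give a basis of $\fm/\fm^2$. It follows that $u_\alpha\in\fm(R\otimes_QL)$, a contradiction.
\end{proof}

\section{Acyclic subcomplexes from a vanishing theorem}

In this section $(Q,\fn,k)$ is a complete regular local ring of dimension $e\ge1$ that contains $\mathbb Q$, and $L$ is the Koszul complex of \ref{Tate}. We set
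$$
N=\fn\oplus L_1\oplus\dots\oplus L_e\,.
$$
This is the kernel of the quasi-isomorphism $L\to k$, so it is an acyclic DG ideal of $L$.

\begin{chunk}
\label{vanishing}
We use the relative Kawamata--Viehweg vanishing theorem, in the generality established by Murayama \cite[Theorem A]{Mur}. The case we need is the following.

Let $W\to\Spec Q$ be a projective surjective morphism, with $W$ regular and integral, and let $\omega_W$ be the dualizing sheaf of $W$ relative to $Q$. If $\cL$ is a globally generated line bundle on $W$ whose restriction to the generic fiber is big, then
$$
\HH^i(W,\omega_W\otimes\cL)=0\qquad\text{for all $i>0$.}
$$
\end{chunk}

\begin{proposition}
\label{Skoda}
Let $E$ be a finitely generated reflexive $Q$-module of rank two. Let $\langle-,-\rangle$ be a nonzero alternating bilinear form on $E$, and let $\fa$ be the ideal of $Q$ generated by its values.

There exist acyclic DG $L$-submodules $S\subseteq L$ and $S'\subseteq E\otimes_QL$ such that
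$$
\fa N\subseteq S\subseteq N\qquad\text{and}\qquad ES\subseteq S'\subseteq EN\,.
$$
\end{proposition}

Here $ES$ and $EN$ denote the images of $E\otimes_QS$ and $E\otimes_QN$ in $E\otimes_QL$.

\begin{proof}
Let $\mathbb K$ be the field of fractions of $Q$. A surjection $Q^b\to E$ defines a $\mathbb K$-point of the Grassmannian of rank two quotients of $Q^b$. Its closure is projective and birational over $\Spec Q$. By Hironaka \cite{Hir}, there is a projective birational morphism
$$
\pi\col X\to\Spec Q
$$
with $X$ regular and integral, which factors through this closure and through the blow-up of $\fn$. The ideal $\cI=\fn\cO_X$ is then invertible. The subsheaf $\cE=E\cO_X$ of the constant sheaf $E\otimes_Q\mathbb K$ is the pull-back of the universal quotient bundle, so it is a globally generated vector bundle of rank two. The form identifies $\det\cE$ with $\fa\cO_X$.

We view $\omega_X$ as a subsheaf of the constant sheaf $\mathbb K$; it agrees with $\cO_X$ where $\pi$ is an isomorphism. The blow-up of $\fn$ is regular, and its relative canonical divisor is $e-1$ times the exceptional divisor. The relative canonical divisor of $X$ over this blow-up is effective. We obtain
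\begin{equation}
\label{discrepancy}
\cO_X\subseteq\omega_X\otimes\cI^{e-1}\,.
\end{equation}
Consider the vector bundles
$$
\cG_0=\omega_X\otimes\det\cE\subseteq\mathbb K\qquad\text{and}\qquad
\cG_1=\omega_X\otimes\det\cE\otimes\cE\subseteq E\otimes_Q\mathbb K\,.
$$

\noindent{\it Claim 1.} $\HH^i(X,\cG_t\otimes\cI^a)=0$ for $t\in\{0,1\}$, all $a\ge0$ and all $i>0$.

This is Griffiths vanishing, and the argument is the usual one, cf.\,\cite[\S 7.3]{Laz}. Let $q\col W\to X$ be the projective bundle of rank one quotients of $\cE$. We have
$$
\omega_W=q^*(\omega_X\otimes\det\cE)\otimes\cO_W(-2)\,.
$$
The line bundle $\cL=\cO_W(t+2)\otimes q^*\cI^a$ is globally generated. It has positive degree on the generic fiber of $W\to\Spec Q$, which is a projective line. Since $q_*\cO_W(t)=\Sym^t\cE$ and the higher direct images vanish, the module in the claim is $\HH^i(W,\omega_W\otimes\cL)$. It is zero by \ref{vanishing}.
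\medskip

\noindent{\it Claim 2.} $\HH^0(X,\cG_0)\subseteq Q$ and $\HH^0(X,\cG_1)\subseteq E$.

If $\fp$ is a prime of $Q$ of height one, then $\pi$ is an isomorphism over $\Spec Q_\fp$. Hence these modules are contained in $Q_\fp$ and $E_\fp$, respectively. The claim follows, as $Q$ and $E$ are reflexive.
\medskip

The subsheaves $\cI^{e-i}\otimes_QL_i$, for $0\le i\le e$, form a subcomplex of $\cO_X\otimes_QL$. If $u$ is a local generator of $\cI$, then this subcomplex is locally isomorphic to the Koszul complex on $x_1/u,\dots,x_e/u$. These elements generate the unit ideal, so the subcomplex is locally split exact, and it stays exact after tensoring with $\cG_t$. By Claim 1 the resulting complexes of global sections are acyclic. Their components are
$$
S_i=\HH^0(X,\cG_0\otimes\cI^{e-i})\otimes_QL_i\qquad\text{and}\qquad
S'_i=\HH^0(X,\cG_1\otimes\cI^{e-i})\otimes_QL_i\,.
$$
By Claim 2, $S$ and $S'$ are subcomplexes of $L$ and $E\otimes_QL$. They are stable under multiplication by $L_1$, because $\cI^{e-i}\subseteq\cI^{e-i-1}$.

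Since $\cG_1=\cG_0\otimes\cE$, we have $ES\subseteq S'$. Acyclicity gives $S_0=\dd S_1\subseteq\fn$ and $S'_0=\dd S'_1\subseteq\fn E$, hence $S\subseteq N$ and $S'\subseteq EN$. For $i\ge1$, the inclusion \eqref{discrepancy} yields $\fa\cO_X\subseteq\cG_0\otimes\cI^{e-i}$, so $\fa L_i\subseteq S_i$. Finally, $\fa\fn=\dd(\fa L_1)\subseteq S_0$. Thus $\fa N\subseteq S$.
\end{proof}

\section{Ideals of height two with three generators}

In this section we apply Proposition \ref{Skoda} to the syzygies of $I$, and we build the DG ideals to which Lemma \ref{criterion} will be applied.

\begin{chunk}
\label{rings}
Throughout Sections 3 and 4, $(Q,\fn,k)$ is a complete regular local ring that contains $\mathbb Q$, and $I\subseteq\fn^2$ is an ideal of height two, minimally generated by $f_1,f_2,f_3$. We set $R=Q/I$ and
$$
K=Q\langle U_1,U_2,U_3\mid \dd U_j=f_j\rangle\,.
$$
Since $I$ has grade two, $\HH_i(K)=0$ for $i\ge2$. Let $E\subseteq K_1$ be the module of cycles of degree one, that is, the module of syzygies of $I$. It is reflexive of rank two, and $E\subseteq\fn K_1$. We write an element $s$ of $E$ as $s=s_1U_1+s_2U_2+s_3U_3$.

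Set
$$
\Delta=U_1U_2U_3,\qquad V_1=U_2U_3,\qquad V_2=U_3U_1,\qquad V_3=U_1U_2\,,
$$
so that $V_mU_j=\delta_{mj}\Delta$. The elements $\sigma_m=\dd V_m\in E$ are the {\it Koszul relations}. The coordinates of $\sigma_m$ are $0$ and, up to sign, the two elements $f_j$ with $j\ne m$.

If $s,t\in E$, then $st$ is a cycle in $K_2$, hence a boundary. The equation
$$
st=\langle s,t\rangle\,\dd\Delta
$$
therefore defines an alternating bilinear form on $E$. Let $\fa$ be the ideal generated by its values; it may be the unit ideal.
\end{chunk}

\begin{lemma}
\label{pairing}
One has $s_m=\langle\sigma_m,s\rangle$ for all $s\in E$ and all $m$. Consequently:
\begin{enumerate}[\quad\rm(1)]
\item $E\subseteq\fa K_1$, $\ K_1E\subseteq\fa K_2$, and $I\subseteq\fa$. In particular, the form is nonzero.
\item If $\sigma_m\in\fn E$, then $s_m\in\fn\fa$ for all $s\in E$, and $f_j\in\fn\fa$ for $j\ne m$.
\end{enumerate}
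\end{lemma}

\begin{proof}
Applying $\dd$ to $V_ms=s_m\Delta$ gives $\sigma_ms=s_m\dd\Delta$, which is the stated formula. It shows that all coordinates of elements of $E$ lie in $\fa$. The $f_j$ are among these coordinates, so (1) holds. The first assertion of (2) is clear from the formula. The second one holds because $\sigma_m\in\fn E\subseteq\fn\fa K_1$.
\end{proof}

\begin{bfchunk}{The three cases.}
\label{cases}
Let $\rho$ be the dimension of the subspace of $E/\fn E$ spanned by $\sigma_1,\sigma_2,\sigma_3$. If $\rho\le2$, then some element of $K_2\smallsetminus\fn K_2$ has its boundary in $\fn E$. As $K_1$ has rank three, that element is the product of the first two members of some basis of $K_1$. After changing the generators of $I$, we may and do assume that $\sigma_3\in\fn E$.

We define subsets $J$ and $\Lambda$ of $\{1,2,3\}$ as follows:
$$
\begin{array}{l|c|c}
 & J & \Lambda\\ \hline
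\rho=0 & \emptyset & \{1,2,3\}\\
\rho=1,2 & \{3\} & \{3\}\\
\rho=3 & \{1,2,3\} & \emptyset
\end{array}
$$
In each case $\sigma_m\in\fn E$ for all $m\in\Lambda$. For $\{j,l,m\}=\{1,2,3\}$, inspection of the table shows:
\begin{enumerate}[\quad\rm(i)]
\item If $j\notin J$, then $l\in\Lambda$ or $m\in\Lambda$.
\item If $j\notin J$ and $l\notin J$, then $m\in\Lambda$.
\end{enumerate}
\end{bfchunk}

\begin{bfchunk}{Some DG ideals.}
\label{ideals}
Let $S$ and $S'$ be given by Proposition \ref{Skoda}. Consider the DG algebra $C=K\otimes_QL$. We call $K_i\otimes_QL$ its component of {\it $U$-degree} $i$, and we view $S'$ as a subset of $K_1\otimes_QL$. We define submodules of $C$ by listing their components of $U$-degrees $0,1,2,3$:
$$
\begin{array}{c|cccc}
 &0&1&2&3\\ \hline
\cN & N & K_1\otimes N & K_2\otimes N & K_3\otimes N\\
\cA & S & K_1\otimes N & K_2\otimes N & K_3\otimes N\\
\cB & 0 & S' & K_2\otimes S & K_3\otimes N\\
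\cZ & 0 & E\otimes L & K_2\otimes L & K_3\otimes L
\end{array}
$$
For each $m\in\Lambda$ we have $\sigma_m\in\fn E$, so we can choose $\eta_m\in E\otimes L_1$ with $\dd\eta_m=\sigma_m$. Then
$$
\zeta_m=V_m-\eta_m
$$
is a cycle of degree two that belongs to $\cZ$. We set
$$
\cV=\cA+\sum_{j\notin J}U_jC\qquad\text{and}\qquad \cW=\cB+\sum_{m\in\Lambda}\zeta_m\cN\,.
$$
\end{bfchunk}

\begin{lemma}
\label{acyclic}
The submodules $\cN,\cA,\cB,\cZ,\cV,\cW$ are DG ideals of $C$. Furthermore:
\begin{enumerate}[\quad\rm(1)]
\item $\cZ\cA\subseteq\cB\subseteq\cW\subseteq\cZ\cap\cA$.
\item $\cN$, $\cA$, $\cB$ and $\cW$ are acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Each entry in the table of \ref{ideals} is a DG $L$-module. Proposition \ref{Skoda} and Lemma \ref{pairing}(1) give the inclusions
\begin{equation}
\label{inclusions}
IN\subseteq S\subseteq N,\qquad ES\subseteq S'\subseteq EN,\qquad (K_1E)N\subseteq K_2\otimes S\,.
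\end{equation}
The differential of $K$ maps $K_3$ into $IK_2$, maps $K_2$ into $E$, maps $K_1$ into $I$, and annihilates $E$. By \eqref{inclusions}, each row of the table is stable under this differential and under multiplication by $K_1$. Hence $\cN$, $\cA$, $\cB$ and $\cZ$ are DG ideals. So is $\cW$, because each $\zeta_m$ is a cycle. If $j\notin J$, then \ref{cases}(i) and Lemma \ref{pairing}(2) give $\dd U_j=f_j\in\fn\fa\subseteq S$. Thus $\cV$ is a DG ideal too.

(1) The products that make up $\cZ\cA$ are as follows. In $U$-degree $1$ we have $ES\subseteq S'$. In $U$-degree $2$ we have $(EK_1)N$ and $K_2\otimes S$, and both lie in $K_2\otimes S$. In $U$-degree $3$ all products lie in $K_3\otimes N$. Hence $\cZ\cA\subseteq\cB$.

The table shows that $\cB\subseteq\cZ\cap\cA$. Since $\zeta_m$ is in $\cZ$ and has no component of $U$-degree $0$, we also have $\zeta_m\cN\subseteq\cZ\cap\cA$.

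(2) Filter $\cN$, $\cA$ and $\cB$ by $U$-degree. The subquotients are direct sums of shifted copies of $N$, $S$ and $S'$, so these three ideals are acyclic.

Since $\zeta_m\cA\subseteq\cB$ by (1), the assignment $(b_m)\mapsto\sum\zeta_mb_m$ defines a surjective chain map of degree two
$$
\bigoplus_{m\in\Lambda}\cN/\cA\longrightarrow\cW/\cB\,.
$$
Note that $\cN/\cA=N/S$. For $b_m\in N$, the component of $\sum\zeta_mb_m$ of $U$-degree $2$ is $\sum V_mb_m$. It lies in $K_2\otimes S$ only if every $b_m$ lies in $S$. The map is thus bijective. Hence $\cW/\cB$ is acyclic, and so is $\cW$.
\end{proof}

\begin{lemma}
\label{products}
The following inclusions hold:
\begin{enumerate}[\quad\rm(1)]
\item $\cV^2\subseteq\cA+\sum_{m\in\Lambda}\zeta_mC$.
\item $\cZ\cV\subseteq\cW+\Delta C$.
\item $\zeta_m(\cN+K_1C)\subseteq\cW+\Delta C$ for each $m\in\Lambda$.
\item $\cA\cap(\cW+\Delta C)=\cW$.
\end{enumerate}
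\end{lemma}

\begin{proof}
(1) If $j$ and $l$ are distinct and not in $J$, then \ref{cases}(ii) gives $U_jU_l=\pm V_m$ for some $m\in\Lambda$. It remains to note that $V_m=\zeta_m+\eta_m$ and $\eta_m\in\cA$.

(2) We know that $\cZ\cA\subseteq\cW$, and clearly $K_1K_2\subseteq\Delta C$. It thus suffices to prove $U_js\in\cW$ for $j\notin J$ and $s\in E$. This element is a sum of two terms of the form $s_lU_jU_l=\pm s_lV_m$, where $\{j,l,m\}=\{1,2,3\}$. By \ref{cases}(i), we have $l\in\Lambda$ or $m\in\Lambda$.

If $l\in\Lambda$, then Lemma \ref{pairing}(2) gives $s_l\in\fn\fa\subseteq S$, so $s_lV_m\in\cB$.

If $m\in\Lambda$, then $s_lV_m=s_l\zeta_m+s_l\eta_m$. The first summand lies in $\zeta_m\cN$, because $s_l\in\fn$. As $s_l\in\fa$, the second one lies in $E(\fa L_1)\subseteq ES\subseteq\cB$.

(3) We have $\zeta_m\cN\subseteq\cW$ by definition, and $\zeta_mU_j=\delta_{mj}\Delta-\eta_mU_j$. The last product lies in $(K_1E)N$, which is contained in $\cB$ by \eqref{inclusions}.

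(4) Since $\cW\subseteq\cA$, the intersection equals $\cW+(\cA\cap\Delta C)$. Now observe that $\cA\cap\Delta C=K_3\otimes N\subseteq\cB$.
\end{proof}

\section{A trivial Massey operation on a Tate complex}

We keep the assumptions of \ref{rings} and \ref{cases}. Our goal is the following result.

\begin{theorem}
\label{operation}
With $J$ as in {\rm\ref{cases}}, the Tate complex $F^J$ has a trivial Massey operation with values in $\fm F^J$.
\end{theorem}

The proof is given at the end of the section. We first lift $F^J$ to $Q$, and then verify the two hypotheses of Lemma \ref{criterion}.

\begin{chunk}
\label{lift}
Let $g_j\in\fn L_1$ be as in \ref{Tate}. Each $g_j-U_j$ is a cycle in $C$, so we can form
$$
D=C\langle Y_j,\ j\in J\mid \dd Y_j=g_j-U_j\rangle\,.
$$
A DG ideal of $C$ extends to a DG ideal of $D$, whose elements are the combinations of the monomials $Y^{(\alpha)}$ with coefficients in the given ideal. Extension preserves sums, products and intersections. It also preserves acyclicity, as one sees from the filtration by the degree in the $Y_j$.

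From now on, $\cN,\cA,\cZ,\cV,\cW$ denote the extended ideals. The conclusions of Lemmas \ref{acyclic} and \ref{products} then hold with $D$ in place of $C$. Note also that
\begin{equation}
\label{boundaries}
\dd D\subseteq\cN+K_1D\,.
\end{equation}

Set $Z=E\oplus K_2\oplus K_3$, so that $\cZ=ZD$. The quotient $K/Z$ is the complex $0\to I\to Q\to0$, hence $K/Z\to R$ is a quasi-isomorphism. Since $D$ is semifree over $K$, we obtain a quasi-isomorphism of DG algebras
\begin{equation}
\label{quism}
D/\cZ=(K/Z)\otimes_KD\longrightarrow R\otimes_KD=F^J\,.
\end{equation}
It sends each $U_j$ to zero.
\end{chunk}

\begin{lemma}
\label{first}
Each class in $\HH_{\ge1}(D/\cZ)$ is represented by the image of an element of $\cV$.
\end{lemma}

\begin{proof}
Let $y\in D$ be homogeneous of positive degree, with $\dd y\in\cZ$. We are free to change $y$ by elements of $\cZ$ and by boundaries. We write $\widetilde y$ for the image of $y$ in
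$$
\widetilde D=D/\cN=k\langle U_1,U_2,U_3\rangle\langle Y_j,\ j\in J\mid\dd Y_j=-U_j\rangle\,.
$$
Let $\chi_j$ be the derivation of the divided power algebra $k\langle Y\rangle$ that lowers the exponent of $Y_j$ by one. Then $\dd c=-\sum_{j\in J}U_j\chi_j(c)$ for $c\in k\langle Y\rangle$.

Since $E\subseteq\fn K_1$, the image of $\cZ$ in $\widetilde D$ is the sum of the components of $U$-degrees $2$ and $3$. After changing $y$ by an element of $\cZ$, we may assume
$$
\widetilde y=c_0+U_1c_1+U_2c_2+U_3c_3\qquad\text{with}\quad c_i\in k\langle Y\rangle\,.
$$
The element $\dd\widetilde y$ has no component of $U$-degree $1$, so $\chi_j(c_0)=0$ for all $j\in J$. As $c_0$ has positive degree, it is zero.
\medskip

\noindent{\it Claim.} After changing $y$ by a boundary, we have $c_j=0$ for all $j\in J$.

If $J=\emptyset$, there is nothing to prove. If $J=\{3\}$, choose $c\in k\langle Y_3\rangle$ with $\chi_3(c)=c_3$, and add to $y$ the boundary of a lift of $c$.

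Assume $J=\{1,2,3\}$, so that $\rho=3$. Let $G$ be the component of $D$ of $U$-degree $0$; it is a free $Q$-module. Write
$$
\dd y=w+\sum_{m=1}^3V_mb_m+\Delta b\qquad\text{with}\quad w\in E\otimes_QG\quad\text{and}\quad b_m,b\in G\,.
$$
The part of the differential of $D$ that preserves the $U$-degree is given by $T_i\mapsto x_i$ and $Y_j\mapsto g_j$. It maps $E\otimes_QG$ into $\fn E\otimes_QG$, because $g_j\in\fn L_1$. The component of $U$-degree $1$ of the equation $\dd\dd y=0$ thus shows that
$$
\sum_{m=1}^3\sigma_mb_m\in\fn E\otimes_QG\,.
$$
The $\sigma_m$ are linearly independent in $E/\fn E$, so $b_m\in\fn G$ for all $m$. Hence $\dd\widetilde y$ has no component of $U$-degree $2$. Since $\widetilde y$ is concentrated in $U$-degree $1$, we conclude that $\dd\widetilde y=0$.

In the present case $\widetilde D$ is the tensor product of the three algebras $k\langle U_j,Y_j\rangle$, so $\HH_{\ge1}(\widetilde D)=0$. Therefore $\widetilde y$ is a boundary, and subtracting a boundary from $y$ we can achieve $\widetilde y=0$. The claim is proved.
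\medskip

We can now write $y=y'+y''$, with $y'\in\cN$ and $y''\in\sum_{j\notin J}U_jD\subseteq\cV$. The element $\dd y'=\dd y-\dd y''$ lies both in $\cN$ and in $\cZ+\cV$. The ideals $\cZ+\cV$ and $\cA$ have the same component of $U$-degree $0$, while $\cN$ and $\cA$ have the same components of positive $U$-degree. It follows that $\dd y'\in\cA$.

Thus $y'$ defines a cycle in $\cN/\cA$, which is acyclic by Lemma \ref{acyclic}(2). We get $y'\in\dd\cN+\cA$, so $y$ differs from an element of $\cV$ by a boundary.
\end{proof}

\begin{lemma}
\label{second}
If $p\in\cV^2$ and $\dd p\in\cZ\cV$, then $p\in\dd\cV+\cZ$.
\end{lemma}

\begin{proof}
Use Lemma \ref{products}(1) to write
$$
p=p'+\sum_{m\in\Lambda}\zeta_mc_m\qquad\text{with}\quad p'\in\cA\quad\text{and}\quad c_m\in D\,.
$$
Since the $\zeta_m$ are cycles, $\dd p'=\dd p-\sum\zeta_m\dd c_m$. By \eqref{boundaries} and parts (2) and (3) of Lemma \ref{products}, this element lies in $\cW+\Delta D$. It also lies in $\cA$, so part (4) gives $\dd p'\in\cW$.

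As $\cW$ is acyclic, there exists $w\in\cW$ with $\dd w=\dd p'$. Then $p'-w$ is a cycle in the acyclic ideal $\cA$, so $p'-w=\dd u$ for some $u\in\cA\subseteq\cV$. We obtain
$$
p=\dd u+\Big(w+\sum_{m\in\Lambda}\zeta_mc_m\Big)\,,
$$
and the expression in parentheses belongs to $\cZ$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{operation}}]
By Lemmas \ref{first} and \ref{second}, we can apply Lemma \ref{criterion}. It gives a trivial Massey operation on $D/\cZ$ with values in the image of $\cV$. Composing with the quasi-isomorphism \eqref{quism}, we obtain a trivial Massey operation on $F^J$.

The image of $\cV$ in $F^J$ is generated by the image of $S$. Since $S\subseteq N$, it is contained in $(\fm,T_1,\dots,T_e)F^J$. Lemma \ref{minimal} finishes the proof.
\end{proof}

\section{The main results}

We can now prove the Main Theorem, together with a description of the denominator.

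\begin{theorem}
\label{main}
Let $(R,\fm,k)$ be a local ring of embedding dimension $e$, such that $k$ has characteristic zero. Let $\widehat R=Q/I$ be a minimal Cohen presentation, and assume that $I$ is generated by at most three elements.

There is a polynomial $d_R(z)\in\mathbb Z[z]$ such that $d_R(z)\Po^R_k(z)=(1+z)^e$, and such that $d_R(z)\Po^R_M(z)\in\mathbb Z[z]$ for each finitely generated $R$-module $M$.

If $R$ is not a complete intersection and $\rho=\rank_k\big(\HH_1(K^R)\cdot\HH_1(K^R)\big)$, then the following hold.
\begin{enumerate}[\quad\rm(1)]
\item If $\rho=0$, then $R$ is Golod and
$$
d_R(z)=1-z\big(\Po^Q_{\widehat R}(z)-1\big)\,.
$$
\item If $\rho=1$ or $\rho=2$, then there is a minimal generator $f$ of $I$ such that the map from $P=Q/(f)$ onto $\widehat R$ is Golod, and
$$
d_R(z)=(1-z^2)\Big(1-z\big(\Po^P_{\widehat R}(z)-1\big)\Big)\,.
$$
\item If $\rho=3$, then $R$ is generalized Golod of level $2$ and, with $F=F^{\{1,2,3\}}$,
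$$
d_R(z)=(1-z^2)^3\Big(1-\sum_{i\ge1}\rank_k\HH_i(F)\,z^{i+1}\Big)\,.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Poincar\'e series and the homology of Koszul and Tate complexes do not change under completion, so we may assume $R=Q/I$. Since $k$ has characteristic zero, $Q$ contains $\mathbb Q$.

If $R$ is a complete intersection with $c$ relations, then the statement holds with $d_R(z)=(1-z^2)^c$, by Tate \cite{Tate} and Gulliksen \cite{Gu74}. Assume that $R$ is not a complete intersection. The height of $I$ is then smaller than its minimal number of generators.

If $I$ has height one, then $I=hI'$ for some $h\in\fn$ and some ideal $I'\subseteq\fn$, because $Q$ is factorial and $I$ is not principal. By a theorem of Shamash \cite{Sha}, see also \cite[Proposition 5.2.5]{Avr98}, the ring $R$ is Golod. In particular $\rho=0$, and the conclusions follow from \ref{Massey}.

In the remaining case $I$ has height two and three minimal generators, so we are in the situation of \ref{rings}. We have isomorphisms
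$$
\HH_1(K^R)\cong I/\fn I\qquad\text{and}\qquad \HH_2(K^R)\cong\Tor_2^Q(R,k)\cong E/\fn E\,.
$$
Under them, the product of the classes of $f_j$ and $f_l$ corresponds, up to sign, to the class of the Koszul relation between $f_j$ and $f_l$. Hence $\rho$ is the number defined in \ref{cases}.

Theorem \ref{operation} now applies, with $J=\emptyset$ in case (1), with $J=\{3\}$ in case (2), and with $J=\{1,2,3\}$ in case (3). In the first two cases we use \ref{Massey}(a), with $f=f_3$ in case (2), and we note that $\HH_i(F^J)$ is $\Tor_i^Q(R,k)$, respectively $\Tor_i^P(R,k)$. In the third case we use \ref{Massey}(b). The formulas for $d_R(z)$ are instances of \eqref{denominator}.
\end{proof}

The Corollary in the introduction follows from Theorem \ref{main} and the fact, due to Roos \cite{Roos}, that the ring $(*)$ is bad.

\begin{remark}
All three cases occur. The ideal $(x^2,xy,y^2)$ has $\rho=0$, and the ideal $(x^2,xy,u^2)$ has $\rho=2$. The three quadrics $x^2$, $y^2$, $ux+vy$ have no linear syzygy, so their Koszul relations are linearly independent in $E/\fn E$ and $\rho=3$.
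\end{remark}

\begin{remark}
Part (1) says that a ring of residue characteristic zero with three relations is Golod if and only if $\HH_1(K^R)\cdot\HH_1(K^R)=0$. No other product, and no higher Massey product, needs to be examined, however large the codepth may be.
\end{remark}

\begin{remark}
The hypothesis on the number of relations is used in two ways. It makes $E$ a module of rank two, and it makes the coordinates of a syzygy values of the alternating form on $E$, see Lemma \ref{pairing}. Multiplication by $\fa$ then carries $EN$ into the acyclic complex $S'$, and this is what forces the relevant products to be boundaries.

The hypothesis on the characteristic is used only to prove Proposition \ref{Skoda}. Theorem \ref{main} therefore holds in any characteristic for those ideals whose module of syzygies satisfies the conclusion of that proposition.
\end{remark}

\end{document}
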